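# Correlation Functions of the Z-Measures with Arbitrary Jack Parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the point processes attached to the z-measures on the Thoma simplex for every Jack parameter $\theta>0$. We give an integral representation of all their correlation functions, the mixed ones included, and show that the lifted correlation functions are limits of those of an explicit two-component log-gas. We then prove that the correlation functions have a scaling limit at the origin and compute the density of the limit process, which depends on the arithmetic nature of $\theta$. We also prove two conjectures stated by Korotkikh, the pairwise disjointness of the z-measures, and a strong approximation of the logarithms of the Thoma parameters by sums of independent exponential variables.

**Contents**

Introduction
1. Growth of Young diagrams
2. The correlation functions
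3. The two-component log-gas
4. Asymptotics at the origin

References

## Introduction

In [B], Borodin computed the correlation functions of the z-measures on the Thoma simplex and found their asymptotics at the origin. These measures are the members with $\theta=1$ of a family introduced by Kerov [Ke], in which the Jack parameter $\theta$ plays the part of $\beta/2$ in random matrix theory. The present paper treats both problems for all $\theta>0$ and all nondegenerate $z,z'$.

We start with the definitions, following [BO2]. The box in row $k+1$ and column $l+1$ of a Young diagram is denoted by $a=(k,l)\in\mathbb Z_+^2$, and boxes are ordered coordinatewise. Put
$$c(a)=l-k\theta,\qquad t_a=\frac{(z+c(a))(z'+c(a))}{\theta},\qquad t=t_{(0,0)}.$$
We always assume that all $t_a$ are positive. By [BO2, Proposition 1.2], this means that one of the following holds:

1. $z'=\bar z$, and $z$ is not of the form $k\theta-l$ with $k,l\in\mathbb Z_+$;
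2. $\theta$ is rational, and $z,z'$ lie between the same two consecutive points of $\mathbb Z+\theta\mathbb Z$.

We call the parameters *exceptional* if $\theta$ is irrational and $z=z'$ is real, and *regular* otherwise. In the regular case $\inf t_a>0$.

The z-measure on diagrams with $n$ boxes is
$$M^{(n)}(\lambda)=\frac{n!}{(t)_n}\,\frac{\prod_{b\in\lambda}\theta t_b}{H(\lambda)H'(\lambda)},$$
where $H$ and $H'$ are the products over the boxes of $\mathrm{arm}+\theta\,\mathrm{leg}+1$ and of $\mathrm{arm}+\theta\,\mathrm{leg}+\theta$. As $n\to\infty$, the law of the row and column lengths divided by $n$ converges to a measure $P$ on the Thoma simplex
$$\Omega=\Big\{\alpha_1\ge\alpha_2\ge\dots\ge0,\ \ \beta_1\ge\beta_2\ge\dots\ge0,\ \ \sum(\alpha_i+\beta_i)\le1\Big\}.$$
Multiplying a $P$-distributed point by an independent gamma variable $\delta$ with parameter $t$, we get the *lifted* measure $\widetilde P$ on triples $\omega=(\alpha,\beta,\delta)$. We write $P_a,\widetilde P_a$ for the measures with parameters $z+c(a),z'+c(a)$.

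To $\omega$ we attach the configuration $X(\omega)$ of *particles* $\alpha_1,\alpha_2,\dots,-\theta\beta_1,-\theta\beta_2,\dots$ in $\mathbb R\setminus\{0\}$. Its correlation functions under $P$ and $\widetilde P$ are denoted by $\rho_N$ and $\tilde\rho_N$. A particle $x$ has *charge* $\kappa(x)$ and *mass* $m(x)$:
$$\kappa(x)=\theta,\quad m(x)=x\quad(x>0);\qquad \kappa(x)=-1,\quad m(x)=|x|/\theta\quad(x<0).$$
A tuple $x=(x_1,\dots,x_N)$ has *type* $a=(k,l)$ if it has $k$ positive and $l$ negative entries. For such a tuple put $\kappa_i=\kappa(x_i)$, $m(x)=\sum m(x_i)$, and
$$\Psi(x;\omega)=\prod_{i=1}^N\prod_{v\in X(\omega)}\Big|1-\frac v{x_i}\Big|^{2\kappa_i\kappa(v)/\theta},$$
$$W(x)=w_a\,e^{-m(x)}\prod_{i<j}|x_i-x_j|^{2\kappa_i\kappa_j/\theta}\prod_i|x_i|^{\kappa_i(z+z'+2c(a)+\kappa_i)/\theta-1},$$
$$w_a=\theta^{\,t_{(k,l)}-t_{(k,0)}}\prod_{i=0}^{k-1}\frac{\Gamma(\theta)}{\Gamma(z-i\theta)\Gamma(z'-i\theta)}\prod_{j=0}^{l-1}\frac{\Gamma(1/\theta)}{\Gamma(k-\frac{z+j}\theta)\Gamma(k-\frac{z'+j}\theta)}.$$

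Our first main result (Theorem 2.4.1) is the formula
$$\tilde\rho_N(x)=W(x)\int\Psi(x;\omega)\,\widetilde P_a(d\omega).\tag{0.1}$$
The second (Theorem 3.3.3) expresses $\tilde\rho_N$ as a limit of ratios of finite-dimensional integrals of elementary functions. The third (Theorem 4.3.1) says that $\varepsilon^N\tilde\rho_N(\varepsilon x)$ converges as $\varepsilon\to0$. For regular parameters the limit process has density $\mathcal C/x$ on the positive half-line and $\theta\,\mathcal C/|x|$ on the negative one, where
$$\mathcal C=\begin{cases}\dfrac{(z-z')\,\sin\pi rz\,\sin\pi rz'}{\pi\theta\,\sin\pi r(z-z')},&\theta\text{ rational with denominator }r,\\[3mm] \dfrac{|\operatorname{Im}z|}{\pi\theta},&\theta\text{ irrational}.\end{cases}\tag{0.2}$$
For $z=z'$ the first expression is understood as a limit.

For $\theta=1$ the correlation functions are known from [B], [B2], and the rate of decay of the Thoma parameters from [BO1]. The closest earlier work is [BO2], where Borodin and Olshanski found the correlation functions of the positive particles, and their limit at the origin, for integer $\theta$. Pfaffian formulas on the lattice for $\theta=2$ are due to Strahov [St]. For general $\theta$, Olshanski [O3] determined the support of $P$ and noted that absolute continuity of its finite-dimensional distributions was unknown. Korotkikh [Ko, Conjectures 3.4 and 3.5] conjectured that $\sum(\alpha_i+\beta_i)=1$ and that the nonzero $\alpha_i$, as well as the nonzero $\beta_j$, are almost surely distinct.

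Formula (0.1) is the analogue of a familiar identity for finite log-gases. A formula of the same kind for the $\mathrm{Sine}_\beta$ process was proved by Assiotis and Najnudel [AN]. A related shift of $z,z'$ occurs in the work of Bufetov and Olshanski [BuO] on Palm measures of the gamma kernel.

Three features of the case $\theta=1$ are not reproduced here. We do not evaluate (0.1) in classical special functions. We give no error term at the origin; Remark 4.3.2 shows that no rate of convergence can hold for all $\theta$. For the non-lifted processes we prove the convergence at the origin only in the sense of measures.

In Chapter 1 we build the z-measures from independent exponential variables, one for each box. This gives disjointness and the first of Korotkikh's conjectures. In Chapter 2 we find the joint law of finitely many largest particles and the remaining configuration, and deduce the second conjecture and (0.1). In Chapter 3 we show that the configuration forgets its large particles, which leads to the log-gas and to log-concavity. Chapter 4 combines log-concavity with the exponential variables to obtain the asymptotics at the origin.

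## 1. Growth of Young diagrams

### 1.1. The growth process

This section collects known facts; see [Ke], [KOO], [BO2, §1] and [O2].

Kerov's transition probabilities $p(\lambda,b)$ are positive when the box $b$ can be added to $\lambda$ and vanish otherwise. They are determined by
$$\sum_b\frac{p(\lambda,b)}{u-c(b)}=\frac1u\prod_{b\in\lambda}\frac{(u-c(b))(u-c(b)-1+\theta)}{(u-c(b)-1)(u-c(b)+\theta)}.\tag{1.1}$$
Expansion at $u=\infty$ gives
$$\sum_bp(\lambda,b)=1,\qquad\sum_bt_b\,p(\lambda,b)=t+|\lambda|.\tag{1.2}$$

Consider the chain that starts at $\varnothing$ and adds $b$ with probability $t_bp(\lambda,b)/(t+|\lambda|)$. Its marginals are the $M^{(n)}$, and its backward transition probabilities do not depend on $z,z'$. By [KOO] and the backward martingale theorem, its normalized row and column lengths converge almost surely to a point $\omega$ with law $P$. Given $\omega$, the $n$th diagram has law $n!\,J_\lambda(\omega)/H(\lambda)$. Here $J_\lambda$ is the monic Jack function, specialized by $p_1=1$ and $p_j=\sum\alpha_i^j+(-\theta)^{j-1}\sum\beta_i^j$ for $j\ge2$. On lifted points one puts $p_1=\delta$.

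The $J_\lambda$ span a dense subspace of $C(\Omega)$, and their integrals are rational in the parameters. Hence $P$ depends weakly continuously on $z,z'$. Transposition of diagrams exchanges $\alpha$ and $\beta$ and replaces $(z,z',\theta)$ by $(-z/\theta,-z'/\theta,1/\theta)$.

We run the chain in continuous time, adding $b$ at rate $t_bp(\lambda,b)$, and denote it by $\lambda(\tau)$. By (1.2), $|\lambda(\tau)|$ is a linear birth process independent of the jump chain. So $e^{-\tau}|\lambda(\tau)|$ converges to a gamma variable $\delta$ with parameter $t$. Given $\delta$, the size is a Poisson process of intensity $\delta$ in the variable $y=e^\tau-1$.

Consequently $e^{-\tau}\lambda(\tau)$ converges almost surely to a point $\omega$ with law $\widetilde P$, and the conditional law of the trajectory given $\omega$ does not depend on $z,z'$. With $\varepsilon=e^{-\tau}$,
$$\mathbb P\{\lambda(\tau)=\lambda\}=\varepsilon^t(1-\varepsilon)^{|\lambda|}\frac{\prod_{b\in\lambda}\theta t_b}{H(\lambda)H'(\lambda)},\qquad \mathbb P\{\lambda(\tau)=\lambda\mid\omega\}=e^{-y\delta}\,\frac{y^{|\lambda|}J_\lambda(\omega)}{H(\lambda)}.\tag{1.3}$$
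The symbols $\mathbb P$ and $\mathbb E$ refer to this process, and in particular to $\widetilde P$.

### 1.2. Independent clocks

Let $L_b$, $b\in\mathbb Z_+^2$, be independent exponential variables with rates $t_b$. Give the box $b$ a clock which shows $\int_0^\tau p(\lambda(s),b)\,ds$ at time $\tau$, and add the box when its clock reaches $L_b$. By lack of memory, this usual random time change produces the process $\lambda(\tau)$. Let $T_a$ be the time at which $a$ is added.

**Lemma 1.2.1.** *Almost surely, for every $a$,*
$$\sum_{b\le a}L_b\le T_a\le L_a+\sum_{b\not\ge a}L_b<\infty.$$

*Proof.* By (1.2), the readings of all the clocks at time $\tau$ add up to $\tau$. The clock of $b$ never exceeds $L_b$. Before time $T_a$ the clocks of the boxes $b>a$ show zero, and at time $T_a$ the clock of each $b\le a$ shows $L_b$. The last sum involves finitely many rows and columns, along which $t_b$ grows quadratically, so it has finite mean. ∎

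For $\theta=1$ the next statement is the disjointness theorem of [KOV].

**Corollary 1.2.2.** *For fixed $\theta$, z-measures with different unordered pairs $\{z,z'\}$ are mutually singular.*

*Proof.* We have $L_b=\int_0^\infty p(\lambda(\tau),b)\,d\tau$, so the conditional law of $(L_b)$ given $\omega$ does not depend on $z,z'$. If two z-measures are not singular, then neither are their liftings, nor the two laws of $(L_b)$.

These two laws are products of exponential laws, with rates $t_b$ and $t_b'$, say. The difference $t_b-t_b'$ is a nonzero polynomial in $c(b)$ of degree at most one. There is a sequence of distinct boxes along which $c(b)$ converges to a point where this polynomial does not vanish. Thus $t_b/t_b'\not\to1$, and the products are singular by Kakutani's theorem. ∎

### 1.3. Remainders

We also call $a=(k,l)$ a *cut*. The particles $\alpha_1,\dots,\alpha_k,-\theta\beta_1,\dots,-\theta\beta_l$ are *old* for this cut and form the tuple $x^a$. The other particles are *new*. Deleting the old particles leaves the *remainder* $\omega^a$, of total mass $\delta_a=\delta-m(x^a)$. Likewise $\lambda^a$ is $\lambda$ without its first $k$ rows and $l$ columns, so that $e^{-\tau}|\lambda^a(\tau)|\to\delta_a$.

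**Lemma 1.3.1.** *We have $\mathbb E[\delta_ae^{T_a}]\le t_a+1$, and $\mathbb P\{\delta_ae^{T_a}<\eta\}\le\eta$ for all $\eta>0$.*

*Proof.* Suppose that the first row of $\lambda$ has length $N$ and that $b$ is an addable box outside it. Telescoping in (1.1) gives
$$p(\lambda,b)=\Big(1-\frac\theta{N-c(b)}\Big)\,p\big(\lambda^{(1,0)},b-(1,0)\big).$$
For a first column of length $N$ the corresponding factor is $1-1/(c(b)+N\theta)$. Both factors lie in $(0,1)$. Hence $p(\lambda,b)\le p(\lambda^a,b-a)$ for $b\ge a$.

By (1.2) for the shifted parameters, $|\lambda^a|$ therefore increases at rate at most $t_a+|\lambda^a|$. So $e^{-s}\big(t_a+|\lambda^a(T_a+s)|\big)$ is a supermartingale with initial value $t_a+1$. Fatou's lemma gives the first claim.

Let $\omega_1$ consist of the old particles only, with total mass $\delta-\delta_a$. The branching rule for Jack functions and its dual have nonnegative coefficients [M, VI.7 and VI.10]. They give $J_\lambda(\omega)\ge J_\lambda(\omega_1)$, and $J_\lambda(\omega_1)=0$ if $a\in\lambda$. Summing the second formula of (1.3) over the diagrams not containing $a$, we obtain
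$$\mathbb P\{T_a>\tau\mid\omega\}\ge e^{-y\delta}e^{y(\delta-\delta_a)}\ge\exp(-\delta_ae^\tau).$$
This implies the second claim. ∎

**Theorem 1.3.2.** *We have $\sum(\alpha_i+\beta_i)=1$ almost surely with respect to $P$.*

*Proof.* Put $\gamma=\delta-\sum(\alpha_i+\beta_i)$ and take $a=(k,[k\theta])$, $k\to\infty$. Then $t_a$ is bounded, $T_a\to\infty$ and $\gamma\le\delta_a$. Since $\mathbb E[\gamma e^{T_a}]$ stays bounded, $\gamma=0$ almost surely. ∎

## 2. The correlation functions

Write $x\succ\omega$ if each $|x_i|$ exceeds the moduli of all particles of $\omega$ with the same sign as $x_i$. Put $\Psi^+(x;\omega)=\Psi(x;\omega)\mathbf 1\{x\succ\omega\}$. Every factor of $\Psi^+$ is at most 1, and $\Psi^+(x;s\omega)$ is nonincreasing in $s>0$.

### 2.1. Removing one particle

**Proposition 2.1.1.** *Let $a=(1,0)$ or $a=(0,1)$. Under $\widetilde P$, the pair $(x^a,\omega^a)$ has law $W(x)\Psi^+(x;\omega)\,dx\,\widetilde P_a(d\omega)$, where $x$ ranges over the corresponding open half-line.*

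*Proof.* By transposition it suffices to take $a=(1,0)$. Let $\lambda$ have first row $N$ and remainder $\mu$. Put $\zeta=t-t_a=z+z'-\theta$. Separating the first row in (1.3), we find that the probability of $\lambda$ equals the probability of $\mu$ for the shifted parameters, multiplied by
$$\varepsilon^{\zeta}(1-\varepsilon)^N\frac{(z)_N(z')_N}{N!\,(\theta)_N}\,\psi_N(\mu).\tag{2.1}$$
Here $\psi_N(\mu)=0$ if $\mu_1>N$, and otherwise
$$\psi_N(\mu)=\prod_{b\in\mu}\Big(1+\frac\theta{N-c(b)}\Big)^{-1}\Big(1+\frac\theta{N-c(b)-1+\theta}\Big)^{-1}\le1.$$

Take $N=[x/\varepsilon]$ with $x>0$. Let $\mu$ be the state at time $-\log\varepsilon$ of the growth process with the shifted parameters, so that $\varepsilon\mu\to\omega$ almost surely.

If $x<\alpha_1(\omega)$, then eventually $\psi_N(\mu)=0$. If $x>\alpha_1(\omega)$, then
$$\log\psi_N(\mu)=-2\theta\sum_{b\in\mu}\frac1{N-c(b)}+O(\varepsilon)\longrightarrow2\theta\sum_i\log\Big(1-\frac{\alpha_i}x\Big)-2\sum_j\log\Big(1+\frac{\theta\beta_j}x\Big).$$
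Indeed, each fixed row or column gives a Riemann sum. The boxes outside the first $K$ rows and $K$ columns contribute $O(\delta_{(K,K)})$, which tends to zero as $K\to\infty$ by Theorem 1.3.2. So $\psi_N(\mu)\to\Psi^+(x;\omega)$.

The other factors of (2.1) are asymptotic to $\varepsilon W(x)$, uniformly on compact subsets of $x>0$. Dominated convergence proves the formula on the event $\{\alpha_1>0\}$, and by transposition its counterpart on $\{\beta_1>0\}$.

It remains to show that $\alpha_1>0$ almost surely. If $\zeta>0$, then (2.1) gives $\mathbb P\{\varepsilon\lambda_1\le\eta\}=O((\eta+\varepsilon)^\zeta)$, which suffices. In general, $\alpha_1=0$ forces $\beta_1>0$ by Theorem 1.3.2. On $\{\beta_1>0\}$ the law of $\omega^{(0,1)}$ is absolutely continuous with respect to $\widetilde P_{(0,1)}$, for which $\zeta$ is larger by 2. Induction finishes the proof. ∎

### 2.2. Removing several particles

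Let $W_a$ be the function $W$ with parameters $z+c(a),z'+c(a)$. If $x$ has type $a$ and $y$ is another tuple, then
$$W(x,y)=W(x)\,\Psi(x;y)\,W_a(y).\tag{2.2}$$
The exponents on the two sides agree by inspection. The constant $w_a$ is a product of one-particle constants along a lattice path from $0$ to $a$. This product does not depend on the path, because $\Gamma(z)\Gamma(1-z/\theta)=-\theta^{-1}\Gamma(z+1)\Gamma(-z/\theta)$. So the constants agree as well. It follows also that $e^{m(x)}W(x)\,dx$ is homogeneous of degree $t-t_a$.

Let $\Delta_a$ be the set of tuples of type $a$, listed with the positive entries first and with strictly decreasing moduli within each sign. Iterating Proposition 2.1.1 and using (2.2), we get the following statement.

**Proposition 2.2.1.** *For every cut $a$, the pair $(x^a,\omega^a)$ has law*
$$W(x)\,\Psi^+(x;\omega)\,dx\,\widetilde P_a(d\omega),\qquad x\in\Delta_a.$$

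**Corollary 2.2.2.** *Under $P$ and under $\widetilde P$, all $\alpha_i,\beta_j$ are almost surely positive, and the particles have pairwise distinct moduli. The support of $P$ is $\Omega$.*

*Proof.* The first statement is immediate. Since $\Psi^+(x;\omega)>0$ when $\omega$ has small total mass, the support of $\widetilde P$ contains every point formed by finitely many distinct particles that carry the whole mass. After normalization such points are dense in $\Omega$. ∎

The statement on the support is the theorem of [O3], reproved here to cover the exceptional parameters explicitly. Theorem 1.3.2 and Corollary 2.2.2 prove the two conjectures of [Ko].

### 2.3. Dilations of the remainder

Let $\hat\omega^a=\omega^a/\delta_a\in\Omega$ be the *shape* of the remainder. By Proposition 2.2.1, given $x^a$ and $\hat\omega^a$, the mass $\delta_a$ has density proportional to
$$s^{t_a-1}g(s),\qquad g(s)=e^{-s}\,\Psi^+(x^a;s\hat\omega^a).\tag{2.3}$$
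The function $g$ is nonincreasing and at most 1. Let $\Theta_{a,h}$ multiply the remainder by $e^{-h}$, $h\ge0$, leaving the old particles in place. Monotonicity of $g$ gives the *dilation inequality*
$$(\Theta_{a,h})_*\widetilde P\le e^{t_ah}\,\widetilde P,\tag{2.4}$$
which also holds conditionally on $x^a$ and $\hat\omega^a$.

We measure the interaction across the cut by
$$A_a=1+\sum_{x\text{ old}}\frac1{|x|},\qquad I_a=\delta_aA_a,\qquad F_a=\sum_{x\text{ old}}\ \sum_{v\text{ new}}\min(1,|v/x|).$$
In this section $C$ denotes constants depending only on $\theta$. If $|v/x|\le1/2$ for all old $x$ and new $v$, then
$$g(\delta_a)\ge e^{-CI_a}.\tag{2.5}$$
This condition holds whenever $I_a\le\eta_0:=1/(2\max(1,\theta))$.

**Lemma 2.3.1.**

(i) *For $\eta\le K$ we have $\mathbb P\{I_a\le\eta\}\ge(\eta/K)^{t_a}\,\mathbb P\{I_a\le K\}$. For $\eta\le\eta_0$ we have $\mathbb P\{I_a\le\eta\}\le C(\eta/\eta_0)^{t_a}$.*

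(ii) *We have $\mathbb E\exp(F_a/C)\le2^{t_a}$.*

(iii) *There is $t^\circ<\infty$ such that, given $\alpha_1,\dots,\alpha_k$, the variable $\log(\alpha_k/\alpha_{k+1})$ stochastically dominates an exponential variable of rate $t^\circ$. The same holds for the $\beta_l$.*

*Proof.* The first part of (i) follows from (2.4), and the second from (2.3) and (2.5).

By (2.3), $\mathbb E[g(\delta_a/2)/g(\delta_a)]\le2^{t_a}$. A pair with $|v/x|=y$ contributes to this ratio a fixed positive power of $(1-y/2)/(1-y)$ if the signs agree, and of $(1+y)/(1+y/2)$ if they differ. The logarithm of each of these fractions is at least $\frac14\min(1,y)$. This proves (ii).

For (iii), apply the conditional form of (2.4) at the cut $(k,[k\theta])$, where $t_a$ is bounded. ∎

By (iii), the number of particles of one sign with $-\log|x|$ in an interval of length $\ell$ is dominated by $1+\mathrm{Poisson}(t^\circ\ell)$. Its exponential moments are therefore bounded uniformly in the position of the interval. Since $\alpha_1,\beta_1\le\delta$, the number of particles with $|x|>\varepsilon$ also has all exponential moments.

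### 2.4. An integral representation

**Theorem 2.4.1.** *For all $\theta>0$ and all $N$, the correlation measures of $\widetilde P$ and $P$ have densities. If $x$ has type $a$, then*
$$\tilde\rho_N(x)=W(x)\int\Psi(x;\omega)\,\widetilde P_a(d\omega),$$
*and this function is finite and continuous on $(\mathbb R\setminus\{0\})^N$. With $m=m(x)$,*
$$\rho_N(x)=\frac{\Gamma(t)}{\Gamma(t_a)}\,e^{m}\,W(x)\,(1-m)^{t_a-1}\int_\Omega\Psi\big(x;(1-m)\omega\big)\,P_a(d\omega)$$
*for $m<1$, and $\rho_N(x)=0$ for $m>1$.*

*Proof.* Fix a sign pattern of type $a$ and a Borel function $\phi\ge0$. We claim that
$$\mathbb E\sum_x\phi(x,\omega\setminus x)=\iint\phi(x,\omega)\,W(x)\,\Psi(x;\omega)\,dx\,\widetilde P_a(d\omega).\tag{2.6}$$
The sum is over tuples of distinct particles with this pattern, and $\omega\setminus x$ is $\omega$ with these particles and their mass removed.

First restrict the sum to particles that are old for a cut $b\ge a$. Apply Proposition 2.2.1 at $b$, and denote the unchosen old particles by $y$. Since $W$ is symmetric, (2.2) turns the resulting measure into
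$$W(x)\,dx\cdot\Psi(x;y\cup\omega')\,\mathbf 1\{x\succ\omega'\}\cdot W_a(y)\,\Psi^+(y;\omega')\,dy\,\widetilde P_b(d\omega'),\qquad y\in\Delta_{b-a}.$$
The last group of factors is the law under $\widetilde P_a$ of the old particles and the remainder at the cut $b-a$. So the restricted sum gives the right side of (2.6) with the extra factor $\mathbf 1\{x\succ\omega^{b-a}\}$. Letting both coordinates of $b$ tend to infinity, we get (2.6) by monotone convergence.

Taking $\phi=\phi(x)$ gives the first formula. For the second, take $\phi$ to be a function of $x/s$, where $s=m(x)+\delta(\omega)$. Pass to the variables $x/s$ and $s$. By the homogeneity of $e^{m(x)}W(x)\,dx$, the variable $s$ enters through $s^{t-1}e^{-s}ds$, which integrates to $\Gamma(t)$.

To prove continuity, let all $|x_i|\ge\varepsilon$, and let $n$ be the number of particles of $\omega$ with modulus greater than $\varepsilon$. For $K>\varepsilon$,
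$$\Psi(x;\omega)\le\prod_v\max(1,|v|/\varepsilon)^{CN}\le(K/\varepsilon)^{CNn}\,e^{C'N\delta/K},$$
where $C,C'$ depend only on $\theta$. For large $K$ the right side is $\widetilde P_a$-integrable, by the Cauchy–Schwarz inequality and the remark after Lemma 2.3.1. Dominated convergence applies. ∎

**Remark 2.4.2.** If $\theta$ is an integer and all $x_i>0$, then $\Psi$ is a product of $2\theta N$ of the "characteristic polynomials" whose averages are computed in [BO2, §2]. This is how hypergeometric functions appear in that case. For general $\theta$ the exponents are not integers.

## 3. The two-component log-gas

From now on the constants $C$ may depend on all the parameters.

### 3.1. Enumeration of the particles

Put $q(a)=\frac{z+z'}2+c(a)$. Then $\theta t_a=q(a)^2-D$, where $D=(z-z')^2/4<1/4$. Define a lattice path by $a_0=(0,0)$, $q_n=q(a_n)$ and
$$a_{n+1}=a_n+(1,0)\ \text{ if }q_n\ge\tfrac{\theta-1}2,\qquad a_{n+1}=a_n+(0,1)\ \text{ otherwise}.$$
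From some index $n_0$ on, $q_n$ stays in $\mathbb T=[-\frac{1+\theta}2,\frac{1+\theta}2)$ and $q_{n+1}\equiv q_n+1\pmod{1+\theta}$. So $(q_n)$ is eventually an orbit of a circle rotation. It is periodic for rational $\theta$ and equidistributed otherwise.

In particular $t^*=\sup_nt_{a_n}$ is finite. Each antidiagonal $k+l=n\ge n_0$ has just one cut with $q\in\mathbb T$. Hence every cut $b$ off the path with $k+l\ge n_0$ satisfies
$$t_b\ge t_*:=\theta^{-1}\big((1+\theta)^2/4-D\big)>0.\tag{3.1}$$

Let $\xi_n$ be the particle that becomes old in the step from $a_n$ to $a_{n+1}$. Its sign is not random. Put $u_n=-\log|\xi_n|$. We abbreviate the index $a_n$ to $n$ in $\delta_n,A_n,I_n,F_n,\hat\omega_n$. The path for the parameters of $P_{a_j}$ is $(a_{j+n}-a_j)_{n\ge0}$.

**Lemma 3.1.1.** *For each $\epsilon>0$ there are $K$ and $r_0$ such that $\widetilde P_{a_j}\{I_n>K\}<\epsilon$ for all $j\ge0$ and $n\ge r_0$.*

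*Proof.* We write the proof for $j=0$. Its constants depend only on $\theta$, $D$, $n_0$ and $\sup|q_n|$, so they serve for all $j$.

Let $a=a_n=(k,l)$. Using Lemma 2.3.1(ii), choose an integer $K_1$ and then $K_2$ so that, outside an event of probability $\epsilon/2$,
$$F_a\le K_1,\qquad\delta\le K_2,\qquad F_b\le K_2\ \text{ whenever }\|b-a\|_\infty\le K_1+1.$$
We take $r_0$ so large that all these $b$ lie in $\mathbb Z_+^2$ and beyond the antidiagonal $n_0$. Let $R$ be the largest ratio $|v/x|$ with $v$ new and $x$ old. Then $I_a\le K_2+CK_1\max(1,R)$, so it is enough to bound $R$.

Suppose $R>1$. Then $R=\theta\beta_{l+1}/\alpha_k$ or $R=\alpha_{k+1}/(\theta\beta_l)$. The two cases are alike, and we consider the first. The particles with moduli in $[\alpha_k,\theta\beta_{l+1}]$ are old positive or new negative ones. There are at most $K_1$ of each kind, because $F_a\le K_1$. So two consecutive moduli in this interval have ratio at least $R^{1/(2K_1)}$.

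The particles above this gap are the old particles of a cut $b=(k',l')$ with $k-K_1\le k'<k$ and $l<l'\le l+K_1$. The bounds on $F_{b+(1,1)}$, $F_{b-(1,1)}$ and $\delta$ give
$$\delta_b\le(1+K_2)(\alpha_{k'+1}+\beta_{l'+1}),\qquad A_b\le(1+2K_2)\Big(\frac1{\alpha_{k'}}+\frac1{\theta\beta_{l'}}\Big).$$
Thus $I_b\le C(1+K_2)^2R^{-1/(2K_1)}$.

The cut $b$ is incomparable with $a$, so it is off the path, and there are at most $K_1^2$ choices for it. By (3.1) and Lemma 2.3.1(i), the probability that this happens with $R>R_0$ tends to zero as $R_0\to\infty$, uniformly in $n$. ∎

### 3.2. Loss of memory

Let $\mathcal G_n$ be the $\sigma$-algebra generated by $\delta,\xi_0,\dots,\xi_{n-1}$. Then $I_n$ is $\mathcal G_n$-measurable. By Proposition 2.2.1, the conditional law of $\hat\omega_n$ given $\mathcal G_n$ is proportional to
$$\Psi^+(x^{a_n};\delta_n\hat\omega)\,P_{a_n}(d\hat\omega).\tag{3.2}$$

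**Proposition 3.2.1.** *There is a sequence $\eta_r\to0$ with the following property. If $f(\hat\omega,I)$ is Borel, $|f|\le1$, and $f$ is 1-Lipschitz in $I$, then for all $n$ and $r$*
$$\mathbb E\,\Big|\,\mathbb E\big[f(\hat\omega_{n+r},I_{n+r})\mid\mathcal G_n\big]-\int f(\hat\omega_r,I_r)\,d\widetilde P_{a_n}\Big|\le\eta_r.$$

*Proof.* Take an independent point $\omega'$ with law $\widetilde P_{a_n}$. Mark its data by primes and shift their indices by $n$, so that both configurations use the cuts $a_j$, $j\ge n$. Put $\mathcal H_j=\mathcal G_j\vee\mathcal G_j'$. Fix $\eta\le\eta_0$, and let $\nu$ be the first $j\ge n$ with $I_j\le\eta$ and $I_j'\le\eta$. This is a stopping time.

On $\{\nu=j\}$, (2.5) and (3.2) show that the conditional laws of $\hat\omega_j$ and $\hat\omega_j'$ are within $C\eta$ of $P_{a_j}$ in total variation. If $j\le n+r$, then $\hat\omega_{n+r}$ is a function of $\hat\omega_j$. Also $I_{n+r}$ differs from a function of $\hat\omega_j$ by $\delta_{n+r}A_j\le\eta$. The same two functions serve for $\omega'$. Writing $f,f'$ for the two values of $f$, we get
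$$\mathbb E\,\big|\mathbb E[f\mid\mathcal G_n]-\mathbb E[f'\mid\mathcal G_n']\big|\le C\eta+2\,\mathbb P\{\nu>n+r\}.$$
By Jensen's inequality we may replace $\mathbb E[f'\mid\mathcal G_n']$ by $\mathbb Ef'$. It remains to prove that, for fixed $\eta$, $\mathbb P\{\nu>n+r\}\to0$ as $r\to\infty$, uniformly in $n$.

Fix $\epsilon$ and take $K,r_0$ from Lemma 3.1.1. Choose an integer $R>2K\max(1,\theta)$. For $b=(k,l)$ with $k+l=R$, let $U_b\subset\Omega$ be the set of points such that all particles have modulus less than $1/(2K)$, the old particles for $b$ are nonzero, and
$$\delta_b\Big(K+\sum_{x\text{ old}}1/|x|\Big)<\eta.$$
This set is open. It contains the point with $k$ positive and $l$ negative particles of mass $1/R$ each.

By Corollary 2.2.2, $P_{a_{n_0}}(U_b)>0$ for all these $b$. By weak continuity, there is $p_0>0$ such that $P_{a_j}(U_b)\ge p_0$ for all $b$ whenever $q_j$ is close enough to $q_{n_0}$. Call such $j$ *suitable*. Since $(q_j)$ is an orbit of a rotation, the suitable indices have bounded gaps.

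Suppose $I_j\le K$ and $\hat\omega_j\in U_b$ with $b=a_{j+R}-a_j$. Then (2.5) applies at $a_j$, and $I_{j+R}<\eta$. So if $j$ is suitable and $I_j,I_j'\le K$, then (3.2) gives
$$\mathbb P\{I_{j+R}\le\eta,\ I_{j+R}'\le\eta\mid\mathcal H_j\}\ge p_1:=(e^{-CK}p_0)^2.$$

For any $L$ and all large $r$, uniformly in $n$, the interval $[n+r_0,n+r-R]$ contains $L$ suitable indices at mutual distances at least $R$. By Markov's inequality, with probability at least $1-4\epsilon$ at least half of them satisfy $I_j,I_j'\le K$. Hence
$$\mathbb P\{\nu>n+r\}\le4\epsilon+(1-p_1)^{L/2}.$$
Letting $L\to\infty$ and then $\epsilon\to0$ completes the proof. ∎

### 3.3. Approximation by finite gases

We use a standard property of log-concave densities; see [Bo], [CS], [SHD].

**Lemma 3.3.1.** *Suppose that log-concave probability densities $f_n$ on $\mathbb R^d$ converge weakly to a probability measure whose support has nonempty interior. Then the limit has a log-concave density $f$, and $f_n\to f$ uniformly on compact subsets of the interior of the support. Moreover, $f_n(x)\le Ce^{-|x|/C}$ for some $C$ and all large $n$.*

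For a tuple $\mathbf n=(n_1,\dots,n_N)$ of distinct indices, let $f_{\mathbf n}$ be the density of $(u_{n_1},\dots,u_{n_N})$. By Proposition 2.2.1, its support is the closure of the open *chamber* in which particles of equal sign are ordered according to their indices. With $s_i=-\log|x_i|$,
$$|x_1\cdots x_N|\,\tilde\rho_N(x)=\sum_{\mathbf n}f_{\mathbf n}(s)\quad\text{a.e.},\tag{3.3}$$
where the sum is over the tuples for which each $\xi_{n_i}$ has the sign of $x_i$.

**Lemma 3.3.2.** *For almost all $s$,*
$$f_{\mathbf n}(s)\le e^{Nt^*}\,\mathbb P\{u_{n_i}\in[s_i,s_i+N],\ i=1,\dots,N\}.$$

*Proof.* We may assume $n_1<\dots<n_N$. Apply (2.4) at the cuts $a_{n_i}$ with parameters $h_i\in[0,1]$. This gives
$$f_{\mathbf n}(s)\le e^{Nt^*}f_{\mathbf n}(s_1+h_1,\ s_2+h_1+h_2,\ \dots).$$
Now integrate over the $h_i$. ∎

Let $\mathcal D_N$ be the set of $N$-tuples of pairwise distinct nonzero reals. Consider the gas of $n$ particles with law
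$$Q_n(dx)=\frac1{Z_n}\,W(x)\Big(1+\sum_{i=1}^n\frac1{|x_i|}\Big)^{-t_{a_n}}dx,\qquad x\in\Delta_{a_n}.$$
Its correlation functions are ratios of finite-dimensional integrals of elementary functions.

**Theorem 3.3.3.** *The constants $Z_n$ are finite. As $n\to\infty$:*

(i) *for each $j$, the law of $(\xi_0,\dots,\xi_{j-1})$ under $Q_n$ converges in total variation to its law under $\widetilde P$;*

(ii) *the $N$th correlation function of $Q_n$ converges to $\tilde\rho_N$ uniformly on compact subsets of $\mathcal D_N$.*

*Moreover, all the densities $f_{\mathbf n}$ are log-concave.*

*Proof.* Let $\phi(I)=(1-I/\eta)_+$ with $\eta\le\eta_0$. By Proposition 2.2.1 and (2.5), the law of $x^{a_n}$ under the measure $\phi(I_n)\widetilde P$ has density
$$e^{O(\eta)}\,\frac{W(x)}{\Gamma(t_{a_n})}\int_0^\infty s^{t_{a_n}-1}\phi(sA_n)\,ds=\mathrm{const}\cdot e^{O(\eta)}\,W(x)\,A_n^{-t_{a_n}}.$$
So $Z_n<\infty$, and the density of $Q_n$ with respect to the $\widetilde P$-law of $x^{a_n}$ equals
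$$e^{O(\eta)}\,\mathbb E[\phi(I_n)\mid x^{a_n}]\big/\,\mathbb E\phi(I_n),\tag{3.4}$$
with $O(\eta)$ uniform in $n$. By Lemmas 2.3.1(i) and 3.1.1, $\mathbb E\phi(I_n)$ is bounded below for fixed $\eta$. Proposition 3.2.1, applied to $\eta\phi$, shows that $\mathbb E[\phi(I_n)\mid\mathcal G_j]/\mathbb E\phi(I_n)\to1$ in $L^1$. The total variation distance in (i) thus has upper limit $O(\eta)$. Since $\eta$ is arbitrary, (i) follows.

In the coordinates $u_i$, the set $\Delta_{a_n}$ is convex. The logarithm of the density of $Q_n$ is the sum of an affine function and positive multiples of
$$-e^{-u_i},\qquad\log\big(1-e^{-(u_j-u_i)}\big),\qquad-\log\big(1+e^{u_i-u_j}\big),\qquad-\log\Big(1+\sum e^{u_i}\Big).$$
All these are concave. By Prékopa's theorem [Pr] the marginals of $Q_n$ are log-concave. By (i) and Lemma 3.3.1, each $f_{\mathbf n}$ is log-concave and is the locally uniform limit, inside its chamber, of the corresponding marginal of $Q_n$.

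By (3.4), these marginals are at most $Cf_{\mathbf n}$. By Lemmas 3.3.2 and 2.3.1(iii), the suprema of the $f_{\mathbf n}$ over a compact set have a finite sum. Hence (3.3) holds everywhere on $\mathcal D_N$, and we may pass to the limit term by term. This proves (ii). ∎

## 4. Asymptotics at the origin

### 4.1. Rate of decay of the Thoma parameters

Put $S_n=\sum_{b\not\ge a_n}L_b$.

**Theorem 4.1.1.** *Let the parameters be regular. Almost surely $u_n=S_n+O(\log n)$, and*
$$-\log\alpha_k=\sum_{i<k}\sum_{j\ge0}L_{(i,j)}+O(\log k),\qquad-\log\beta_l=\sum_{j<l}\sum_{i\ge0}L_{(i,j)}+O(\log l).$$
*Consequently, under both $P$ and $\widetilde P$, the variables $\log\alpha_k$ and $\log\beta_l$ are asymptotically normal, and almost surely*
$$\alpha_k^{1/k}\to e^{-1/\mathcal C},\qquad\beta_l^{1/l}\to e^{-1/(\theta\mathcal C)},$$
*with $\mathcal C$ given by (0.2). For exceptional parameters both limits are zero.*

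*Proof.* All estimates below hold almost surely for large $n$. Since $t_a=O(1+\|a\|^2)$, Lemma 1.3.1 and the Borel–Cantelli lemma give
$$T_a+\log\delta_a=O\big(\log(2+\|a\|)\big)\tag{4.1}$$
simultaneously for all cuts $a$.

By Lemma 2.3.1(ii), $F_{n+1}\le\ell:=\lceil K\log n\rceil$ for a suitable constant $K$. So at most $\ell$ of the particles that are new for $a_{n+1}$ have modulus at least $|\xi_n|$. The moduli of the others add up to at most $\ell|\xi_n|$. Hence
$$C^{-1}\ell^{-1}\,\delta_{a_{n+1}+(\ell,\ell)}\le|\xi_n|\le C\delta_n.\tag{4.2}$$

Let $\mathbf l=(\ell+2,\ell+2)$, and let $B_n$ be the set of boxes that are neither $\le a_n-\mathbf l$ nor $\ge a_n+\mathbf l$. This set is covered by $O(\ell)$ rows and columns together with the two quadrants of boxes incomparable with $a_n$. In the regular case $t_b\ge(1+q(b)^2)/C$. So each row or column contributes $O(1)$ to $\sum_{B_n}1/t_b$, and each quadrant contributes at most
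$$C\sum_{i\le n}\sum_{j\ge1}(i+j)^{-2}=O(\log n).$$
For $y=\frac12\inf t_b$ we have $\mathbb E\exp\big(y\sum_{B_n}L_b\big)\le\exp\big(2y\sum_{B_n}1/t_b\big)$. Therefore $\sum_{B_n}L_b=O(\log n)$.

Put $\Sigma_n=\sum_{b\le a_n-\mathbf l}L_b$. By Lemma 1.2.1, the times $T_a$ of the two cuts in (4.2) lie between $\Sigma_n$ and $\Sigma_n+\sum_{B_n}L_b$. So do $S_n$ and the sum over rows or columns that the theorem associates with $\xi_n$. Together with (4.1) and (4.2), this proves the three approximations.

The row sums $\sum_jL_{(i,j)}$ are independent. They have bounded third moments and variances bounded below, so the strong law and the central limit theorem apply. The mean of the $i$th row sum is
$$\sum_{j\in\mathbb Z}\frac\theta{(z+j-i\theta)(z'+j-i\theta)}+O(1/i).$$
For irrational $\theta$, its average over $i$ is $\int_{\mathbb R}\theta\,|z+y|^{-2}dy=\pi\theta/|\operatorname{Im}z|$. For $\theta$ with denominator $r$, the average is
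$$\frac1r\sum_{j\in\mathbb Z}\frac\theta{(z+j/r)(z'+j/r)}=\frac{\pi\theta\,\sin\pi r(z-z')}{(z-z')\sin\pi rz\,\sin\pi rz'}.$$
In both cases this is $1/\mathcal C$. The limit for the $\beta_l$ follows because $l/k\to\theta$ along the path. Lifting changes all the logarithms by the same finite amount, so these conclusions hold under $P$ too.

In the exceptional case (4.1) and (4.2) remain valid and give $u_n\ge\sum_{j\le n}L_{a_j}-O(\log n)$. The mean of $L_{a_j}$ is $\theta/q_j^2$, the $q_j$ are equidistributed in $\mathbb T$, and $\int_{\mathbb T}q^{-2}dq=\infty$. Truncating these means and applying the strong law, we get $u_n/n\to\infty$. ∎

### 4.2. A local limit theorem

In this section the parameters are regular. We say that a bounded sequence $y_n$ has *uniform mean* $\bar y$ if $r^{-1}(y_n+\dots+y_{n+r-1})\to\bar y$ as $r\to\infty$, uniformly in $n$. By periodicity or Weyl's theorem, bounded piecewise continuous functions of $q_n$ have uniform means. So do uniform limits of such sequences.

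Put $\mu_n=\mathbb ES_n$ and $\sigma_n^2=\operatorname{Var}S_n$. The increment $S_{n+1}-S_n$ is the sum of the $L_b$ along a ray starting at $a_n$. These increments are independent. Their means and variances are piecewise continuous functions of $q_n$, bounded above and away from zero. Thus $\mu_{n+1}-\mu_n$ has a uniform mean $\bar\mu>0$, and $\sigma_n^2/n$ has a positive limit. By Theorem 4.1.1, $v_n=(u_n-\mu_n)/\sigma_n$ converges in law to a standard normal variable, whose density we denote by $\varphi$.

If $y_n$ has uniform mean $\bar y$, then
$$\sum_n\frac{y_n}{\sigma_n}\,\varphi\Big(\frac{T-\mu_n}{\sigma_n}\Big)\longrightarrow\frac{\bar y}{\bar\mu},\qquad T\to+\infty.\tag{4.3}$$
To see this, choose $n^*$ with $\mu_{n^*}=T+O(1)$. For $|n-n^*|\le K\sqrt{n^*}$ we have $\mu_n-T=\bar\mu(n-n^*)+o(\sqrt{n^*})$ and $\sigma_n\sim\sigma_{n^*}$. Grouping these terms into long blocks gives a Riemann sum. The other terms contribute little when $K$ is large, since $|\mu_n-T|\ge|n-n^*|/C-C$. This last estimate also holds with $e^{-|v|/C}$ in place of $\varphi(v)$.

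Fix $0=d_1<d_2<\dots<d_N$ and a pattern of $N$ signs. Let $\mathcal N$ be the set of $n$ for which $(\xi_{n+d_i})$ has this pattern. Put $g_n=(u_{n+d_i}-u_n)_{i=2}^N$. Let $f_n(s,g)$ and $f_n(g)$ be the densities of $(u_n,g_n)$ and of $g_n$; for $N=1$ the variable $g$ is absent. For $n\in\mathcal N$ the vectors $g_n$ range over the same open chamber $G$.

**Proposition 4.2.1.** *As $n\to\infty$ in $\mathcal N$:*

(a) $\sigma_nf_n(\mu_n+\sigma_nv,g)\le Ce^{-(|v|+|g|)/C}$ *for large $n$;*

(b) $\sigma_nf_n(\mu_n+\sigma_nv,g)-\varphi(v)f_n(g)\to0$ *uniformly on compact subsets of $\mathbb R\times G$.*

*Moreover,*

(c) *the sequence $\mathbf 1\{n\in\mathcal N\}f_n(g)$ has a uniform mean, uniformly for $g$ in compact subsets of $G$.*

*Proof.* The relations $\delta_{n+1}=m(\xi_{n+1})+\delta_{n+2}$ and $A_{n+1}=A_n+1/|\xi_n|$ give
$$\frac{I_{n+1}}{(C+I_{n+2})(1+CI_n)}\le\Big|\frac{\xi_{n+1}}{\xi_n}\Big|\le CI_{n+1}.$$
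By Lemmas 3.1.1 and 2.3.1(i), both $I_n$ and $1/I_n$ are tight. Hence $g_n$ is tight.

From any subsequence we can therefore extract a further one along which $q_n$ converges, the signs of $\xi_n,\dots,\xi_{n+d_N}$ are constant, and $g_n$ converges in law. Note that $g_n$ is a function of $\hat\omega_n$. By (2.5) and (3.2), the law of $\hat\omega_n$ is at least
$$e^{-C\eta_0}\,\mathbb P\{I_n\le\eta_0\}\,P_{a_n}\ge P_{a_n}/C.$$
Along the subsequence, $P_{a_n}$ converges to a z-measure with regular parameters, which has full support. So the limit law of $g_n$ has support $\overline G$.

For fixed $r$, Theorem 4.1.1 gives $u_n-u_{n-r-1}=o(\sigma_n)$, and $u_{n-r-1}$ is $\mathcal G_{n-r}$-measurable. By Proposition 3.2.1, the covariance of bounded uniformly continuous functions of $v_n$ and of $g_n$ has upper limit $O(\eta_r)$. Since $r$ is arbitrary, $(v_n,g_n)$ converges to a product law with standard normal first factor.

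The laws of $(v_n,g_n)$ and of $g_n$ are log-concave by Theorem 3.3.3. Lemma 3.3.1 gives (a) and (b) along the subsequence, together with locally uniform convergence of $f_n(g)$ in $G$. As the initial subsequence was arbitrary, (a) and (b) follow, and the $f_n(g)$ are equicontinuous on compact subsets of $G$.

By this equicontinuity, it suffices for (c) to treat $\mathbf 1\{n\in\mathcal N\}\,\mathbb E\chi(g_n)$, with $\chi$ continuous and compactly supported in $G$. By Proposition 3.2.1, this quantity is within $O(\eta_r)$ of its analogue for $\widetilde P_{a_{n-r}}$ at the index $r$. The analogue is a function of $q_{n-r}$ alone. It is piecewise continuous, because the first $r+d_N+1$ steps of the path depend on $q_{n-r}$ in a piecewise constant way, and z-measures depend continuously on their parameters. Letting $r\to\infty$ proves (c). ∎

### 4.3. Lifted processes

**Theorem 4.3.1.** *For all $\theta>0$, all nondegenerate $z,z'$ and all $N$, the limit*
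$$\rho_N^{\mathrm{tail}}(x)=\lim_{\varepsilon\to+0}\varepsilon^N\tilde\rho_N(\varepsilon x)$$
*exists, uniformly on compact subsets of $\mathcal D_N$. The limits are the correlation functions of a unique point process on $\mathbb R\setminus\{0\}$. This process is invariant under dilations, and $\varepsilon^{-1}X(\omega)$ converges to it in law. For regular parameters,*
$$\rho_1^{\mathrm{tail}}(x)=\frac{\mathcal C}x\quad(x>0),\qquad\rho_1^{\mathrm{tail}}(x)=\frac{\theta\,\mathcal C}{|x|}\quad(x<0).$$
*For exceptional parameters the limit process is empty.*

*Proof.* Put $\varepsilon=e^{-T}$. By (3.3), we must study $\sum_{\mathbf n}f_{\mathbf n}(s_1+T,\dots,s_N+T)$ with $s$ in a compact set. Let $Y_T$ be the number of $u_n$ in the window $[T-K,T+K]$. Take $K$ so large that this window contains all the intervals arising from Lemma 3.3.2. All moments of $Y_T$ are bounded uniformly in $T$, and the sum is at most $C\,\mathbb EY_T^N$. Each single term tends to zero.

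*Regular parameters.* Group the tuples $\mathbf n$ according to the relative order of their entries and the differences $d_i$ from the smallest entry. By Proposition 4.2.1 and (4.3), the sum over each group converges uniformly. It remains to show that the tuples with $\max n_i-\min n_i\ge d$ contribute little when $d$ is large.

By Lemma 3.3.2 and the Cauchy–Schwarz inequality, their contribution is at most $C\,\mathbb P(E)^{1/2}$. Here $E$ is the event that the window contains some $u_n$ and $u_{n'}$ with $n'\ge n+d$. Particles of one sign are ordered, and each sign occurs along the path with bounded gaps. So on $E$ we have $u_{n+d'}-u_n\le2K$ for some $d'\in[d,d+C]$. Applying Proposition 4.2.1 with $N=2$, and then (4.3), we get
$$\limsup_{T\to\infty}\mathbb P(E)\le\frac{2K}{\bar\mu}\sum_{d\le d'\le d+C}\ \sup_n\,\mathbb P\{u_{n+d'}-u_n\le2K\}.\tag{4.4}$$
Let $n''\ge n$ be the first index for which $\xi_{n''}$ has the sign of $\xi_{n+d'}$. Then $u_{n''}-u_n$ is tight. By Lemma 2.3.1(iii), $u_{n+d'}-u_{n''}$ dominates a sum of at least $d/C-C$ independent exponential variables of rate $t^\circ$. So the right side of (4.4) tends to zero as $d\to\infty$, and the limit exists.

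For $N=1$, formula (4.3) gives $x\rho_1^{\mathrm{tail}}(x)=\pi_+/\bar\mu$ for $x>0$, where $\pi_+$ is the frequency of positive particles along the path. Since $u_n/n\to\bar\mu$, we have $-k^{-1}\log\alpha_k\to\bar\mu/\pi_+$. By Theorem 4.1.1, $\pi_+/\bar\mu=\mathcal C$. The frequency of negative particles is $\theta\pi_+$, which gives the formula for $x<0$.

*Exceptional parameters.* Since the moments of $Y_T$ are bounded, it suffices to prove that $\mathbb EY_T\to0$. By transposition, it is enough to show that $\sum_k\mathbb P\{s_k\in[T,T+1]\}\to0$, where now $s_k=-\log\alpha_k$.

Let $r$ be a large denominator of a continued fraction convergent of $\theta$. Among any $r$ consecutive integers $j$, there is one with $z-j\theta$ within $2/r$ of an integer. Hence for each large $k$ there is a cut $(j,l)$ with
$$k-r\le j=j(k)<k,\qquad t_{(j,l)}\le\eta:=\frac4{\theta r^2}.$$
Apply (2.4) at this cut with $2\le h\le1/\eta$:
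$$\mathbb P\{s_k\in[T,T+1]\}\le e\cdot\mathbb P\{s_{j(k)}\le T+1,\ s_k\in[T+h,T+h+1]\}.$$
Integration over $h$ gives
$$(1/\eta-2)\,\mathbb P\{s_k\in[T,T+1]\}\le e\cdot\mathbb P\{s_{j(k)}\le T+1<s_k\}.$$
At most $r$ of the events on the right can occur simultaneously. So the upper limit of our sum is at most $er/(1/\eta-2)=O(1/r)$. Now let $r\to\infty$.

*The limit process.* In both cases the rescaled correlation functions are locally bounded, uniformly in $T$, and converge almost everywhere. The numbers of particles in compact sets have uniformly bounded exponential moments. The method of moments gives convergence in law and uniqueness of the limit process. It is invariant under dilations because the limit is taken over all $\varepsilon\to0$. ∎

**Remark 4.3.2.** For $\theta=1$ the convergence has a power rate [B, Theorem 4.1.1]. No rate holds for all $\theta$. Indeed, fix $z=iy=-z'$ with $y>0$. For $\theta$ with denominator $r$, formula (0.2) gives $\mathcal C=\frac y{\pi\theta}\tanh\pi ry$, which differs from the value $\frac y{\pi\theta}$ valid for irrational $\theta$.

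Let $\epsilon(x)$ be any positive continuous function tending to zero as $x\to+0$. Consider the set of $\theta$ such that
$$\Big|x\tilde\rho_1(x)-\frac y{\pi\theta}\Big|\le K\epsilon(x)\qquad\text{for all }0<x<1.$$
This set is closed. Indeed, the moments of $m(x)\rho_1(x)\,dx$ are the averages of the power sums, which are continuous in $\theta$, so the first correlation measure is vaguely continuous in $\theta$. The set contains no rational point. By Baire's theorem, the error is not $O(\epsilon(x))$ for a residual set of irrational $\theta$.

### 4.4. Non-lifted processes

For $\theta=1$, the lifted and non-lifted asymptotics were shown in [B] to coincide by two separate computations. The following argument deduces one from the other.

**Theorem 4.4.1.** *As $\varepsilon\to+0$, the measures $\varepsilon^N\rho_N(\varepsilon x)\,dx$ converge vaguely on $(\mathbb R\setminus\{0\})^N$ to $\rho_N^{\mathrm{tail}}(x)\,dx$.*

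*Proof.* Let $\chi$ be smooth and compactly supported in $(\mathbb R\setminus\{0\})^N$. Put $\Phi(T)=\int\chi(e^Tx)\rho_N(x)\,dx$. The event $|\log\delta|\le1$ has positive probability and is independent of the normalized configuration. So the uniform bounds on the moments of particle counts pass from $\widetilde P$ to $P$. Hence $\Phi$ and $\Phi'$ are bounded on $\mathbb R$.

The lifted analogue of $\Phi(T)$ is $\mathbb E\,\Phi(T+\log\delta)$. By Theorem 4.3.1 it tends to $\int\chi\rho_N^{\mathrm{tail}}$ as $T\to+\infty$. The characteristic function $\Gamma(t+iy)/\Gamma(t)$ of $\log\delta$ has no real zeros.

The Wiener–Pitt Tauberian theorem states that a bounded uniformly continuous function has a limit at $+\infty$ if its convolution with a probability density whose Fourier transform has no zeros does, and that the two limits agree. Therefore $\Phi(T)\to\int\chi\rho_N^{\mathrm{tail}}$. ∎
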